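\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=2.4cm]{geometry}
\setenumerate[0]{label=(\alph*)}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\GG}{\mathbf G}
\newcommand{\XX}{\mathbf X}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\af}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Wt}{\widetilde W}
\newcommand{\KW}{{}^K\widetilde W}
\newcommand{\Adm}{\operatorname{Adm}}
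\newcommand{\KAdm}{{}^K\!\operatorname{Adm}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\tor}{\mathrm{tor}}

\title[Hasse invariants at parahoric level]{Hasse invariants at parahoric level:\\ Existence, optimal bounds and affineness of strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when an Ekedahl--Kottwitz--Oort--Rapoport (EKOR) stratum admits a Hasse invariant whose weight is a power of a given Hodge line bundle. The criterion holds for every connected reductive group over $\QQ_p$, every parahoric subgroup and every $p$. We deduce that a single ample Hodge line bundle works for all strata once $p$ exceeds an explicit bound. For a minuscule cocharacter of an unramified group, the bound is at most the Coxeter number. For the Siegel varieties defined by a chain of $r$ lattices, the condition is $p>r$, and this is optimal for every $r$. As applications, we prove that above the bound, EKOR strata are affine in minimal compactifications of Hodge-type Shimura varieties with bad reduction, and that affine Deligne--Lusztig varieties meet every Schubert variety in an affine scheme.
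\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The special fiber of a Shimura variety with parahoric level carries the EKOR stratification of He--Rapoport \cite{HR}. It is the Ekedahl--Oort stratification at hyperspecial level and the Kottwitz--Rapoport stratification at Iwahori level.

At hyperspecial level, each stratum is cut out in its closure by the non-vanishing of a Hecke-equivariant section of a power of the Hodge line bundle. These \emph{Hasse invariants} are due to Boxer \cite{Bo} in PEL types A and C, and to Goldring--Koskivirta \cite{GK2} in Hodge type. They show that the strata are affine in the minimal compactification, which strengthens Oort's theorem that they are quasi-affine \cite{Oo}.

At other levels, the general result has been quasi-affineness. It was proved by G\"ortz--Yu for the Siegel variety with Iwahori level \cite{GY2}, conjectured in general in \cite{HR}, and proved by Shen--Yu--Zhang for Kisin--Pappas models, subject to one of the He--Rapoport axioms \cite[Th.~C]{SYZ}. Particular strata are understood better because they are Deligne--Lusztig varieties \cite{GY1} or central leaves \cite[Th.~E]{SYZ}. To our knowledge, it has remained open whether the theory of Hasse invariants of ample weight extends to all EKOR strata. We show that it does above an explicit bound on $p$, and that it fails in general below that bound.

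\subsection{Hasse invariants on EKOR strata}\label{sec-intro-def}
Fix a prime $p$. Put $k=\overline{\mathbf F}_p$, $\Oc=W(k)$ and $L=\Oc[1/p]$, with Frobenius $\sigma$. Let $G$ be a connected reductive $\QQ_p$-group and $\Gc$ a parahoric $\ZZ_p$-model of $G$. Put $K=\Gc(\Oc)$ and let $K_1$ be its pro-unipotent radical.

The group $K$ acts on the perfect ind-scheme $Y=LG/K_1$ by $\gamma\cdot g=\gamma g\sigma(\gamma)^{-1}$. The orbits $Y_w$ are the \emph{EKOR strata}. They are indexed by a subset $\KW$ of the Iwahori--Weyl group. A conjugacy class of cocharacters $\mu$ singles out a finite subset $\KAdm(\mu)\subset\KW$, which indexes the strata of Shimura varieties. See \S\ref{sec-notation} for details.

By a \emph{lattice} we mean a $\ZZ_p$-lattice $\Lambda$ in a faithful representation $V$ of $G$ such that $K$ stabilizes $\Lambda_{\Oc}$. Its \emph{Hodge line bundle} $\omega_\Lambda$ is the $K$-equivariant line bundle on $Y$ whose fiber at $g$ is the relative determinant $\det(\Lambda:g\Lambda)$. For a symplectic embedding of Shimura data, it pulls back to a positive power of the usual Hodge line bundle (\S\ref{sec-models}). We adopt the terminology used for $G$-Zips in \cite{GK1}.

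\begin{definition}
A \emph{Hasse invariant} for $(\omega_\Lambda,Y_w)$ is a $K$-invariant section of a positive power of $\omega_\Lambda$ on the closure $\overline Y_w$ whose non-vanishing locus is $Y_w$. We call $\omega_\Lambda$ a \emph{Hasse generator} for $(\Gc,\mu)$ if one exists for every $w\in\KAdm(\mu)$.
\end{definition}

\subsection{The criterion}
Let $\Ac$ be the apartment, $\af$ the base alcove and $\ff\subset\overline{\af}$ the facet of $K$. Write $\Inv(w)$ for the finite set of affine roots which are negative on $\af$ and positive on $w\af$. In Lemma~\ref{lem-point} we attach to each lattice $\Lambda$ a $\sigma$-fixed point $y_\Lambda\in\overline{\ff}$.

\begin{theorem}\label{th-criterion}
Let $\Lambda$ be a lattice and $w\in\KW$.
\begin{enumerate}
\item A positive power of $\omega_\Lambda$ has a $K$-invariant trivialization on $Y_w$.
\item A Hasse invariant for $(\omega_\Lambda,Y_w)$ exists if and only if
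\begin{equation}\label{eq-criterion}
\sum_{j\geq1}p^{-j}\,a\bigl((w\sigma)^jy_\Lambda\bigr)>0\qquad\text{for all }a\in\Inv(w).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{rmk}
Condition \eqref{eq-criterion} is an affine counterpart of the inequalities used by Deligne--Lusztig \cite[\S9]{DL} and, for $G$-Zips, in \cite[\S3]{GK2}. As in those works and in \cite{Bo}, orders of vanishing are computed on Schubert varieties. Lemma~\ref{lem-point} controls the Hodge line bundle through the Weyl and Galois symmetry of the weights of $V$. This technique is used in \cite[\S4]{GK1} to prove that the Hodge character is quasi-constant.
\end{rmk}

\subsection{The uniform bound}\label{sec-intro-bound}
On each component of the affine Dynkin diagram, add up the marks of the simple affine roots which do not vanish on $\ff$. Let $N(K)$ be the largest of these sums. Thus $N(K)=1$ if $K$ is hyperspecial, and $N(K)$ is the largest Coxeter number of a component if $K$ is Iwahori.

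Let $d(\mu)$ be the width of $\mu$ (\S\ref{sec-width}). One has $d(\mu)\le1$ if $G$ splits over $L$ and $\mu$ is minuscule. In \S\ref{sec-marks} we define a canonical point $y_K\in\ff$. Call a lattice $\Lambda$ \emph{ample} if $K$ has finite index in the stabilizer of $\Lambda_\Oc$ in $G(L)$, and \emph{balanced} if moreover $y_\Lambda=y_K$.

\begin{theorem}\label{th-uniform}
Balanced lattices exist. If $\Lambda$ is balanced and $p>N(K)\,d(\mu)$, then $\omega_\Lambda$ is a Hasse generator for $(\Gc,\mu)$.
\end{theorem}

The group $G$ may be wildly ramified and $\mu$ need not be minuscule. For hyperspecial $K$ and minuscule $\mu$, the condition on $p$ is empty, in agreement with \cite{Bo,GK1,GK2}.

For other $K$, a condition on $p$ is unavoidable. A parahoric subgroup of $GSp(2g)$ is the stabilizer of a self-dual periodic lattice chain, and $N(K)$ is the number of lattices in a period.

\begin{theorem}\label{th-optimal}
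Let $r\geq1$, and let $\mu$ denote the Siegel cocharacter of $GSp(2g)$. The following are equivalent:
\begin{enumerate}
\item For every $g$ and every parahoric model $\Gc$ of $GSp(2g)$ with $N(K)=r$, the pair $(\Gc,\mu)$ has a Hasse generator.
\item One has $p>r$.
\end{enumerate}
If $p\leq r$, then already for $g=6r$ there are such a $\Gc$ and a single $w\in\KAdm(\mu)$ such that no $\omega_\Lambda$ has a Hasse invariant on $Y_w$.
\end{theorem}

\subsection{Applications I: Shimura varieties with bad reduction}
Let $(\GG,\XX)$ be a Shimura datum of Hodge type with cocharacter $\mu$, and let $G=\GG_{\QQ_p}$. Let $S$ be the special fiber over $k$ of the canonical integral model of level $\Gc(\ZZ_p)K^p$, with $K^p$ sufficiently small \cite{PR,DHKZ}. Write $S_w$ for its EKOR strata, $\overline S_w$ for their closures in $S$, and $S^{\min}$ for the minimal compactification. Following \cite{LS}, let $S_w^{\min}$ be the closure of $S_w$ in $S^{\min}$ minus the closure of $\overline S_w\setminus S_w$. All these subschemes are given the reduced structure.

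\begin{theorem}\label{th-shimura}
Assume $p>N(K)\,d(\mu)$. There is a symplectic embedding of $(\GG,\XX)$ whose Hodge line bundle $\omega$ is ample on $S$ and such that, for every $w$:
\begin{enumerate}
\item A positive power of $\omega$ has a section on $\overline S_w$ which is equivariant for the prime-to-$p$ Hecke action and whose non-vanishing locus is $S_w$.
\item The immersion $S_w\to S$ is affine, and $S_w\cap Z$ is affine for every closed subscheme $Z\subset S$ which is proper over $k$. In particular, $S_w$ is affine if $S$ is proper.
\item If $\GG^{\mathrm{ad}}$ has no $\QQ$-simple factor isomorphic to $PGL(2)$, then $S_w^{\min}$ is affine.
\end{enumerate}
\end{theorem}

Part (c) uses the recent extension of the universal shtuka to toroidal compactifications by Mao--Wu \cite{MW}.

On the Siegel variety with Iwahori level, the locus of $p$-rank zero is proper and is a union of strata \cite[\S2]{GY2}. Hence:

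\begin{corollary}
If $p>2g$, then every Kottwitz--Rapoport stratum of $p$-rank zero in the Siegel variety of genus $g$ with Iwahori level is affine.
\end{corollary}

\subsection{Applications II: Affine Deligne--Lusztig varieties}
For $b\in G(L)$ and $w\in\KW$, put
\[
X_w(b)=\{gK\in LG/K\mid g^{-1}b\sigma(g)K_1\in Y_w\}.
\]
For Iwahori $K$, this is the usual affine Deligne--Lusztig variety in the affine flag variety. The next result is an analogue of the affineness theorem \cite[Th.~9.7]{DL}. The width $d(w)$ is defined in \S\ref{sec-width}.

\begin{theorem}\label{th-adlv}
Assume $p>N(K)\,d(w)$. For every $b\in G(L)$, the intersection of $X_w(b)$ with any Schubert variety of $LG/K$ is an affine scheme.
\end{theorem}

\subsection{Outline}
Notation is fixed in \S\ref{sec-notation}. The point $y_\Lambda$ and the balanced lattices are constructed in \S\ref{sec-point}. Th.~\ref{th-criterion} is proved in \S\ref{sec-criterion}, and Ths.~\ref{th-uniform} and~\ref{th-optimal} are deduced from it in \S\ref{sec-bound}. The applications are given in \S\ref{sec-applications}, which ends with a question on small primes. Appendix~\ref{app} tabulates $N(K)$.

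\section{Notation and structure theory}\label{sec-notation}

\subsection{The apartment}
We refer to \cite{HaR} and \cite[\S2]{HR} for this material.

\subsubsection{Affine roots}
Let $T$ be a maximal $L$-split torus of $G$ which is defined over $\QQ_p$. Let $W_0$ be its relative Weyl group, $\Wt$ the Iwahori--Weyl group and $\Ac$ the apartment of $T$ in the reduced building. The translation space $E$ of $\Ac$ is the span of the coroots in $X_*(T)_\RR$. Write $\nu\mapsto\nu_E$ for the $W_0$-equivariant projection onto $E$. For $\nu\in X_*(T)$, the element $\nu(p)$ acts on $\Ac$ by the translation $-\nu_E$. These elements form a normal subgroup of finite index in $\Wt$.

We may assume that $\ff$ lies in the closure of a $\sigma$-stable alcove $\af\subset\Ac$. Let $I\subset K$ be the corresponding Iwahori subgroup.

The reflections in the walls of $\Ac$ generate the affine Weyl group of a reduced root system $\Sigma$. After choosing a special vertex as origin, the \emph{affine roots} are the functions $a=\alpha+n$ with $\alpha\in\Sigma$ and $n\in\ZZ$. They are permuted by $\Wt$ and $\sigma$. The reflection in $a$ is $s_ax=x-a(x)a^\vee$, where $a^\vee=\alpha^\vee$. If $G$ splits over $L$, then $\Sigma$ is the root system of $G$.

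Let $W_K$ be generated by the reflections fixing $\ff$, and let $\KW$ be the set of $w\in\Wt$ which have minimal length in $W_Kw$. Equivalently, no wall containing $\ff$ separates $\af$ from $w\af$. For such $w$ one has $\ell(uw)=\ell(u)+\ell(w)$ for all $u\in W_K$.

\subsubsection{The point $y_K$}\label{sec-marks}
The simple affine roots of a component $C$ of the affine Dynkin diagram satisfy $\sum_{a\in C}n_aa=1$, where the positive integers $n_a$ are the marks. Let $N_C$ be the sum of the $n_a$ over those $a\in C$ which do not vanish on $\ff$. Then $N(K)=\max_CN_C$.

Define $y_K$ as follows: for $a\in C$, put $a(y_K)=0$ if $a$ vanishes on $\ff$, and $a(y_K)=1/N_C$ otherwise. Then $y_K\in\ff$, $\sigma y_K=y_K$ and $N_{\sigma C}=N_C$. Every affine root belonging to the component $C$ takes a value in $N_C^{-1}\ZZ$ at $y_K$.

\subsubsection{Width}\label{sec-width}
The class $\mu$ determines a $W_0$-orbit of translation elements of $\Wt$. Let $W_0\nu_\mu\subset E$ be the corresponding orbit of vectors. The set $\Adm(\mu)$ consists of the elements which lie below one of these translations in the Bruhat order. Put $\KAdm(\mu)=\KW\cap W_K\Adm(\mu)W_K$ and
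\[
d(\mu)=\max_{\alpha\in\Sigma}|\alpha(\nu_\mu)|,\qquad d(w)=\max_{\alpha\in\Sigma}|\alpha(wy_K-y_K)|.
\]

\begin{lemma}\label{lem-width}
If $w\in\KAdm(\mu)$, then $d(w)\leq d(\mu)$.
\end{lemma}
\begin{proof}
We recall the argument of \cite{KR}. Put $y=y_K$. It suffices to show that $wy-y$ lies in the convex hull of $W_0\nu_\mu$. Since $W_K$ fixes $y$, it is enough to treat the elements of $\Adm(\mu)$. The claim is clear for the maximal ones.

Suppose it holds for $v$, and let $a=\alpha+n\in\Inv(v)$. Put $z=vy-y$. Then $s_avy-y=z-a(vy)\alpha^\vee$, and $0\le a(vy)\le a(vy)-a(y)=\alpha(z)$. So $s_avy-y$ lies on the segment from $z$ to $s_\alpha z$. The claim follows by descending induction in the Bruhat order.
\end{proof}

\subsection{Loop groups}
We use Witt vector loop groups and perfect schemes over $k$, as in \cite{Zhu,BS}. We regard $K$ and $I$ as perfect group schemes. Schubert varieties are perfections of projective varieties, and all actions on bounded subschemes below factor through finite-dimensional quotients.

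\subsubsection{Torus characters}\label{sec-torus}
Let $\overline T$ be the perfection of the special fiber of the split $\Oc$-model of $T$. Teichm\"uller lifts embed $\overline T$ in $I$, and $I$ is the semidirect product of $\overline T$ with a pro-unipotent group containing $K_1$. So each $\lambda\in X^*(T)$ gives a character of $I$. As characters of $I$,
\begin{equation}\label{eq-frob}
\lambda\circ\sigma=p\,\sigma^{-1}\lambda .
\end{equation}

Let $s$ be a simple reflection, with simple affine root $a_s$ and parahoric subgroup $P_s\supset I$. Then $P_s/I$ is a perfect projective line. The line bundle of its base point is $I$-equivariant. On its fibers at the base point and at $s$, the torus $\overline T$ acts by $-\alpha_s$ and $0$ respectively. Here $\alpha_s$ is a root of $T$ which is a positive multiple of the gradient of $a_s$.

\subsubsection{Determinants}\label{sec-det}
For two $W(R)$-lattices $M,M'$ over a perfect ring $R$, Bhatt--Scholze construct a line bundle $\det(M:M')$ on $\operatorname{Spec}R$ \cite[Th.~5.7]{BS}. It is functorial, it is multiplicative in chains, and it equals $\det_R(M/M')$ when $M'\subset M$ and $M/M'$ is a projective $R$-module. The bundle $M'\mapsto\det(\Lambda:M')$ is ample on the affine Grassmannian of $GL(\Lambda)$ \cite[Th.~8.3]{BS}.

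We write $\omega_\Lambda$ for its pullback to any of $LG/K$, $LG/I$ and $Y$. It is nef on the first two. If $\Lambda$ is ample, then $gK\mapsto g\Lambda$ has finite fibers, so $\omega_\Lambda$ is ample on every Schubert variety of $LG/K$.

\subsubsection{Strata}\label{sec-strata}
For $v\in\Wt$, put $Z_v=IvI/K_1\subset Y$. We use the following theorem of Lusztig and He, in the form \cite[Th.~6.1]{HR}: the sets $Y_w=K\cdot Z_w$, for $w\in\KW$, are exactly the $K$-orbits in $Y$, and they are pairwise distinct.

A \emph{$\Gc$-shtuka} on a perfect $k$-scheme $S$ is a $\Gc$-torsor $\mathcal E$ over its Witt vectors, together with an isomorphism $\sigma^*\mathcal E[1/p]\to\mathcal E[1/p]$. Local trivializations of $\mathcal E$ give a morphism $S\to[K\backslash Y]$. The preimage of $Y_w$ is the EKOR stratum $S_w$. Both $\omega_\Lambda$ and its Hasse invariants pull back along this morphism.

\begin{lemma}\label{lem-descent}
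Let $q:Z'\to Z$ be the perfection of a proper surjective morphism of $k$-schemes of finite type, and let $\Lc$ be a line bundle on $Z$. A section of $q^*\Lc$ which is constant on the fiber over each $k$-point descends to $Z$.
\end{lemma}
\begin{proof}
Its two pullbacks to $Z'\times_ZZ'$ agree at all $k$-points. They are therefore equal, because perfect schemes are reduced. Now apply $v$-descent \cite[Th.~4.1]{BS}.
\end{proof}

\section{The Hodge line bundle as a point of the apartment}\label{sec-point}

\subsection{The point attached to a lattice}
Let $\Lambda\subset V$ be a lattice, and let $V_L=\bigoplus_\xi V_\xi$ be the decomposition under $T$. The form
\[
B(\nu,\nu')=\sum_\xi\dim V_\xi\,\langle\xi,\nu\rangle\langle\xi,\nu'\rangle
\]
on $X_*(T)_\RR$ is positive definite. It is invariant under $W_0$, and also under $\sigma$ because $V$ is defined over $\QQ_p$.

For $\lambda\in X^*(T)_\RR$, define $\lambda^\sharp\in E$ by $B(\lambda^\sharp,\nu)=\langle\lambda,\nu\rangle$ for all $\nu\in E$. The map $\lambda\mapsto\lambda^\sharp$ commutes with $W_0$ and $\sigma$. It sends each root to a positive multiple of its coroot.

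The lattice $\Lambda_\Oc$ is stable under $T(\Oc)$, so it is the sum of its weight spaces $\Lambda_\xi$. For $v\in\Wt$, the torus $\overline T$ therefore acts on the fiber of $\omega_\Lambda$ at $vI\in LG/I$ by the character
\[
\theta(v)=\sum_\xi[\Lambda_\xi:(v\Lambda)_\xi]\,\xi .
\]
Here $[M:M']$ is the relative length, which is the length of $M/M'$ when $M'\subset M$.

\begin{lemma}\label{lem-point}
There is a unique point $y_\Lambda\in\Ac$ such that
\[
\theta(v)^\sharp=y_\Lambda-vy_\Lambda\qquad\text{for all }v\in\Wt.
\]
It is rational, it is fixed by $\sigma$, and it lies in $\overline\ff$.
\end{lemma}
\begin{proof}
Additivity of lengths gives $\theta(vv')=\theta(v)+v\theta(v')$. Hence $v*x=vx+\theta(v)^\sharp$ is an affine action of $\Wt$ on $\Ac$, and we are looking for its fixed points.

If $v=\nu(p)$, then $\theta(v)=\sum_\xi\dim V_\xi\langle\xi,\nu\rangle\xi$, so $\theta(v)^\sharp=\nu_E$. Thus $v*x=x$, and the action factors through a finite group. Averaging gives a rational fixed point $y_\Lambda$. It is unique because $E^{W_0}=0$.

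Since $\Lambda$ is defined over $\ZZ_p$, one has $\theta(\sigma v)=\sigma\theta(v)$. By uniqueness, $\sigma y_\Lambda=y_\Lambda$. Since $\theta$ vanishes on $W_K$, this group fixes $y_\Lambda$.

Finally, let $s$ be a simple reflection. By \S\ref{sec-torus}, the degree $e$ of $\omega_\Lambda$ on $P_s/I$ satisfies $\theta(s)-\theta(1)=e\alpha_s$. Hence $e\alpha_s^\sharp=a_s(y_\Lambda)a_s^\vee$. As $\omega_\Lambda$ is nef, $a_s(y_\Lambda)\geq0$. So $y_\Lambda$ is a $W_K$-fixed point of $\overline\af$, that is, a point of $\overline\ff$.
\end{proof}

\subsection{Balanced lattices}
The $\sigma$-fixed points of $\overline\ff$ form a rational polytope, which contains $y_K$ in its relative interior. Let $z_1,\dots,z_m$ be its vertices and let $K^{(i)}\supset K$ be the parahoric subgroup of $z_i$. Since $K^{(i)}$ is bounded and $\sigma$-stable, every representation of $G$ contains a $\ZZ_p$-lattice whose extension to $\Oc$ is $K^{(i)}$-stable.

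\begin{lemma}\label{lem-balanced}
Let $\Lambda_0\subset V_0$ be an ample lattice. For $1\le i\le m$, let $\Lambda_i$ be a $K^{(i)}$-stable lattice in a power $V_0^{e_i}$. Then $\bigoplus_{i=0}^m\Lambda_i^{n_i}$ is balanced for suitable integers $n_0\geq1$ and $n_1,\dots,n_m\geq0$.
\end{lemma}
\begin{proof}
Since $z_i$ is a vertex of the polytope, it is the only $\sigma$-fixed point in the closure of its facet. Lemma~\ref{lem-point}, applied to $K^{(i)}$, gives $y_{\Lambda_i}=z_i$.

Both $\theta$ and $B$ are additive in direct sums. So the point attached to $\bigoplus\Lambda_i^{n_i}$ is the barycenter of $y_{\Lambda_0},z_1,\dots,z_m$ with weights $n_0,n_1e_1,\dots,n_me_m$. Every rational point in the relative interior of the polytope is such a barycenter with $n_0\ge1$. The direct sum is ample because it has $\Lambda_0$ as a summand.
\end{proof}

Ample lattices exist: a closed immersion $\Gc\to GL(\Lambda_0)$ gives a lattice whose stabilizer is exactly $K$. Hence balanced lattices exist.

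\section{Proof of the criterion}\label{sec-criterion}

We first compute the divisor of a section on a Demazure resolution (\S\ref{sec-orders}). We then descend that section from $I$ to $K$ (\S\ref{sec-descend}).

\subsection{Set-up}
Fix $\Lambda$ and $w\in\KW$. Put $y=y_\Lambda$ and $y_j=(w\sigma)^jy$. Since $\sigma y=y$, one has $y_1=wy$. The linear part of $w\sigma$ has finite order, so the sequence $y_{j+1}-y_j$ is periodic. We may thus form the barycenter
\begin{equation}\label{eq-x}
x=(p-1)\sum_{j\geq1}p^{-j}y_j=y+\sum_{j\geq0}p^{-j}(y_{j+1}-y_j).
\end{equation}
Condition \eqref{eq-criterion} says that $a(x)>0$ for all $a\in\Inv(w)$.

Choose a reduced expression $w=s_1\cdots s_\ell\tau$, with $\tau$ of length zero. Then $\Inv(w)=\{a_1,\dots,a_\ell\}$, where $a_i=-s_1\cdots s_{i-1}a_{s_i}$. Omitting $s_i$ from the expression gives $s_{a_i}w$. Consider the Demazure resolution
\[
\pi:D=P_{s_1}\times^I\cdots\times^IP_{s_\ell}/I\longrightarrow LG/I,\qquad[g_1,\dots,g_\ell]\longmapsto g_1\cdots g_\ell\tau I.
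\]
Let $D_i$ be the irreducible divisor $\{g_i\in I\}$, and let $D^\circ$ be the complement of $\bigcup D_i$. The proper map $\pi$ identifies $D^\circ$ with $IwI/I$ and sends each $D_i$ into a union of cells of length less than $\ell$. The variety $D$ is covered by perfect affine spaces in which the $D_i$ are coordinate hyperplanes or empty.

The base point of $P_{s_i}/I$ defines an $I$-equivariant line bundle $\Oc(D_i)$ on $D$, with an invariant section $t_i$ cutting out $D_i$. Let $\epsilon_i$ be the $\overline T$-fixed point $[s_1,\dots,s_{i-1},1,s_{i+1},\dots,s_\ell]$. It lies on $D_i$ and on no other $D_j$. So $\overline T$ acts trivially on $\Oc(D_j)_{\epsilon_i}$ for $j\neq i$. By \S\ref{sec-torus}, it acts on $\Oc(D_i)_{\epsilon_i}$ by $\beta_i=-s_1\cdots s_{i-1}\alpha_{s_i}$. Note that $\beta_i^\sharp$ is a positive multiple of $a_i^\vee$.

\subsection{Orders of vanishing}\label{sec-orders}
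In the next lemma, equivariant Picard groups are tensored with $\QQ$. The projection $Y\to LG/I$ is $I$-equivariant, for $\sigma$-conjugation on the source and left translation on the target.

\begin{lemma}\label{lem-orders}
There is an $I$-equivariant line bundle $\Mc$ on $LG/I$ such that:
\begin{enumerate}
\item The pullback of $\Mc$ to $Y$ is $I$-equivariantly isomorphic to $\omega_\Lambda$.
\item One has $\pi^*\Mc\cong\bigotimes_i\Oc(D_i)^{o_i}$ equivariantly, where $o_i\in\QQ$ is a positive multiple of $a_i(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a character $\lambda$, let $k(\lambda)$ be the trivial line bundle with $I$ acting through $\lambda$, and let $\Lc(\lambda)=LG\times^Ik(\lambda)$. Their characters at $vI$ are $\lambda$ and $v\lambda$ respectively.

The pullback of $\Lc(\lambda)$ to $Y$ is trivialized by $g\mapsto[g,1]$. For $\gamma\in I$ one has $[\gamma g,1]=[\gamma g\sigma(\gamma)^{-1},\lambda(\sigma\gamma)]$. By \eqref{eq-frob}, this pullback is therefore $k(p\sigma^{-1}\lambda)$. Hence, for every $\lambda\in X^*(T)_\QQ$, the bundle
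\[
\Mc=\omega_\Lambda\otimes k(-\lambda)\otimes\Lc(p^{-1}\sigma\lambda)
\]
satisfies (a). Its character at $vI$ is $\chi(v)=\theta(v)-\lambda+p^{-1}v\sigma\lambda$.

Choose $\lambda=(1-p^{-1}w\sigma)^{-1}\theta(w)$, so that $\chi(w)=0$. Lemma~\ref{lem-point} gives $\theta(w)^\sharp=y_0-y_1$. Expanding the inverse as a geometric series and using \eqref{eq-x}, we find $\lambda^\sharp=y-x$. Put $x'=y-p^{-1}\sigma\lambda^\sharp$. Then, for all $v$,
\[
\chi(v)^\sharp=(y-vy)-(y-x)+p^{-1}v\sigma\lambda^\sharp=x-vx'.
\]
Taking $v=w$ gives $wx'=x$. Consequently
\begin{equation}\label{eq-chi}
\chi(s_{a_i}w)^\sharp=x-s_{a_i}x=a_i(x)\,a_i^\vee .
\end{equation}

The stabilizer of $wI$ in $I$ is generated by $\overline T$ and a pro-unipotent group. As $\chi(w)=0$, it acts trivially on the fiber of a power of $\Mc$. This power thus has an $I$-invariant trivialization on the orbit $D^\circ$. The divisor of the trivialization is supported on $\bigcup D_i$. So there is an isomorphism $\pi^*\Mc\cong\bigotimes\Oc(D_i)^{o_i}$ which carries it to a monomial in the $t_i$. The isomorphism is equivariant because both sections are invariant.

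Comparing characters at $\epsilon_i$ gives $\chi(s_{a_i}w)=o_i\beta_i$. Together with \eqref{eq-chi}, this proves (b).
\end{proof}

\subsection{Descent to the parahoric subgroup}\label{sec-descend}

\begin{lemma}\label{lem-length}
If $v\in\Wt$ and $\ell(v)<\ell(w)$, then $Z_v\cap Y_w=\emptyset$.
\end{lemma}
\begin{proof}
Let $g\in IwI$ and $\gamma\in IuI$, with $u\in W_K$. Since $w\in\KW$, one has $\gamma g\in IuwI$ and $\ell(uw)=\ell(u)+\ell(w)$. Right multiplication by $\sigma(\gamma)^{-1}\in I\sigma(u)^{-1}I$ lowers the length of a double coset by at most $\ell(u)$. So $\gamma g\sigma(\gamma)^{-1}$ lies in a double coset of length at least $\ell(w)$.
\end{proof}

Put $\widehat Y=K\times^I(D\times_{LG/I}Y)$, and let $q:\widehat Y\to Y$ be the action map. It is proper, since $\pi$ and $K/I$ are. The scheme $\widehat Y$ is irreducible, with dense open subscheme $\widehat Y^\circ=K\times^IZ_w$. Hence $q(\widehat Y)=\overline Y_w$. By Lemma~\ref{lem-length},
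\begin{equation}\label{eq-preimage}
q^{-1}(Y_w)=\widehat Y^\circ .
\end{equation}

Fix a $k$-point $z\in Y_w$. The fiber $q^{-1}(z)$ is proper and lies in $\widehat Y^\circ$. It meets every $K$-orbit of $\widehat Y^\circ$, because $Y_w$ is a single orbit. A $K$-invariant regular function on $\widehat Y^\circ$ therefore takes finitely many values, and so it is constant.

\begin{proof}[Proof of Th.~\ref{th-criterion}]
Take $n\geq 1$ sufficiently divisible. By Lemma~\ref{lem-orders}, the monomial $\prod t_i^{no_i}$ induces a $K$-invariant trivialization $\hat h$ of $q^*\omega_\Lambda^n$ on $\widehat Y^\circ$. Locally on $K/I$ and $D$, the scheme $\widehat Y$ is the product of $K/I$, $D$ and $I/K_1$. So a positive power of $\hat h$ extends by zero to a section on $\widehat Y$ if and only if all $o_i>0$, and then $\hat h$ itself does. By Lemma~\ref{lem-orders}(b), this is equivalent to \eqref{eq-criterion}.

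On the proper scheme $q^{-1}(z)$, the section $\hat h$ takes finitely many values in the line $(\omega_\Lambda^n)_z$, and they are nonzero. The stabilizer of $z$ in $K$ permutes these values, so it acts on the line by a character of finite order. After replacing $n$ by a multiple, this character is trivial. Then $\omega_\Lambda^n$ has a $K$-invariant trivialization $h$ on the orbit $Y_w$. This proves (a).

The ratio $\hat h/q^*h$ is a $K$-invariant function on $\widehat Y^\circ$, hence a constant. We scale $h$ so that $q^*h=\hat h$.

Suppose \eqref{eq-criterion} holds. By \eqref{eq-preimage}, the extension of $\hat h$ by zero is constant on every fiber of $q$. By Lemma~\ref{lem-descent}, it descends to a section on $\overline Y_w$. This section is $K$-invariant and its non-vanishing locus is $Y_w$.

Conversely, let $h'$ be a Hasse invariant. Since $Y_w$ is an orbit, suitable positive powers of $h'$ and $h$ agree on $Y_w$ up to a scalar. By \eqref{eq-preimage}, a positive power of $\hat h$ then extends by zero to $\widehat Y$. Hence \eqref{eq-criterion} holds.
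\end{proof}

\section{The uniform bound and its optimality}\label{sec-bound}

\subsection{Positivity}
For $y=y_K$, the first nonzero term of the series \eqref{eq-criterion} is positive. The bound on $p$ ensures that it outweighs the later terms.

\begin{lemma}\label{lem-positive}
Let $w\in\KW$ and assume $p>N(K)\,d(w)$. Then \eqref{eq-criterion} holds for every balanced lattice.
\end{lemma}
\begin{proof}
Put $F=w\sigma$ and $y_j=F^jy_K$. Then $F\af=w\af$, and $y_j$ lies in the closure of $F^j\af$. Let $a\in\Inv(w)$ belong to the component $C$, and put $e_j=N_C\,a(y_j)$. We make three observations.

First, $a\circ F^j$ is an affine root belonging to a $\sigma$-conjugate of $C$. So $e_j\in\ZZ$ by \S\ref{sec-marks}. The linear part of $F$ permutes $\Sigma$, so $|e_{j+1}-e_j|\le N(K)d(w)<p$. Hence
\[
e_{j+1}-e_j\geq-(p-1).
\]

Second, the wall of $a$ separates $\af$ from $w\af$, so it does not contain $\ff$. Thus $e_0<0\le e_1$. The differences $e_{j+1}-e_j$ are periodic, so infinitely many of them are positive. In particular, there is a least $n\geq1$ with $e_n\neq0$.

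Third, suppose that $a$ is positive on $F^j\af$ and that $e_j=0$. Then $a\circ F^j$ vanishes on $\ff$ and is positive on $\af$. Since $w\in\KW$, it is also positive on $F\af$. In other words, $a$ is positive on $F^{j+1}\af$. Starting from $j=1$, we conclude that $a$ is positive on $F^n\af$. Hence $e_n\geq1$.

It follows that $e_{n+i}\geq1-i(p-1)$ for all $i\geq0$, with strict inequality for some $i$. Therefore
\[
p^n\sum_{j\geq1}p^{-j}e_j>\sum_{i\geq0}p^{-i}\bigl(1-i(p-1)\bigr)=\frac p{p-1}-(p-1)\frac p{(p-1)^2}=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Th.~\ref{th-uniform}]
Balanced lattices exist by \S\ref{sec-point}. The second assertion follows from Lemmas~\ref{lem-width} and~\ref{lem-positive} and Th.~\ref{th-criterion}.
\end{proof}

\subsection{A counter-example when $p\le r$}
For $G=GSp(2g)$, identify $\Ac$ with $\RR^g$ so that the affine roots are $\pm x_m\pm x_{m'}+n$ and $\pm2x_m+n$. Then $\sigma$ acts trivially, and $W_0\nu_\mu=\{\pm\frac12\}^g$. The coset of the affine Weyl group containing $\Adm(\mu)$ is identified with the set of signed permutations followed by translations in $(\frac12+\ZZ)^g$. By a theorem of Kottwitz--Rapoport \cite{KR}, an element $v$ of this coset lies in $\Adm(\mu)$ if and only if
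\begin{equation}\label{eq-perm}
vx-x\in[-\tfrac12,\tfrac12]^g\qquad\text{for all }x\in\af.
\end{equation}

\begin{proof}[Proof of Th.~\ref{th-optimal}]
Since $d(\mu)=1$, Th.~\ref{th-uniform} shows that (b) implies (a). Assume now that $p\le r$. In particular $r\geq2$.

\smallskip
\emph{Step 1: The facet.} For $0\le c<r$, define functions $P_c,Q_c:\ZZ\to\ZZ$ by
\begin{align*}
(P_c(0),P_c(1),P_c(2))&=(c-1,\,c+1,\,c+1), & P_c(j+3)&=P_c(j)+r,\\
(Q_c(0),Q_c(1),Q_c(2))&=(c,\,c,\,c+r), & Q_c(j+3)&=Q_c(j)+2r.
\end{align*}
Their successive differences repeat the patterns $(2,0,r-2)$ and $(0,r,r)$. In both cases the differences lie in $[0,r]$, they are not all $0$, and they are not all $r$.

Put $g=6r$. Label the coordinates of $\RR^g$ as $x_{u,i}$, where $u$ is one of these $2r$ functions and $i\in\{0,1,2\}$. Extend the notation to all $i\in\ZZ$ by $x_{P_c,i+3}=x_{P_c,i}+1$ and $x_{Q_c,i+3}=x_{Q_c,i}+2$. Define an element $v$ of the above coset and a point $y$ by
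\[
(vx)_{u,i}=x_{u,i+1}-\tfrac12,\qquad y_{u,i}=u(i)/r .
\]
Let $\ff$ be the facet of $y$ and $K$ its parahoric subgroup. The numbers $\pm y_{u,i}$ represent exactly $r$ classes modulo $\ZZ$. So the lattice chain has $r$ members per period, and $N(K)=r$.

\smallskip
\emph{Step 2: The alcove and the element $w$.} Put $y_j=v^jy$. Let $R$ be the set of affine roots which vanish at all $y_j$, $j\ge0$. It is a finite root system, stable under $v$. Let $\af$ be the alcove containing
\[
y+\sum_{j=1}^3\varepsilon^j(y_j-y)+\varepsilon^4\nu,
\]
where $\nu$ is a regular vector and $\varepsilon>0$ is small. Since $v^3$ is a translation, an affine root vanishing at $y_0,\dots,y_3$ lies in $R$. So the sign on $\af$ of an affine root $a\notin R$ is that of the first nonzero term of $a(y_0),a(y_1),\dots$. We take $\af$ as base alcove.

Apply this rule to the affine roots $a=x_{u,i+1}-x_{u,i}$ and $1-a$. By Step 1, both are positive on $\af$. Thus $v$ satisfies \eqref{eq-perm}, and $v\in\Adm(\mu)$.

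Let $R^+\subset R$ consist of the roots which are positive on $\af$. Choose $v_0$ in the Weyl group of $R$ such that $w=v_0v$ preserves $R^+$. The element $v_0$ lies in $W_K$. It fixes pointwise the common zero set of $R$, which is $v$-stable and contains $\overline\ff$. Hence $w^jy'=v^jy'$ for all $y'\in\overline\ff$ and all $j$.

Let $a$ be an affine root vanishing at $y$. Then $a$ and $a\circ w$ have the same sign on $\af$. This follows from the rule above if $a\notin R$, and from the choice of $v_0$ if $a\in R$. So no wall containing $\ff$ separates $\af$ from $w\af$. We conclude that $w\in\KAdm(\mu)$.

\smallskip
\emph{Step 3: Failure of the criterion.} Let $\Lambda$ be any lattice and put $y'=y_\Lambda$. Since $y'\in\overline\ff$, one has $y'_{u,i}=\psi(u(i))$ for a nondecreasing function $\psi:\ZZ\to\RR$ with $\psi(c+r)=\psi(c)+1$. Choose $0\le c<r$ such that $\delta=\psi(c+1)-\psi(c)$ is at most $1/r$. Then $\delta\le1/p$.

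Consider $a=x_{P_c,0}-x_{Q_c,0}$. One has $a(y)=-1/r$ and $a(wy)=1/r$, so $a\in\Inv(w)$. The numbers $f_j=a(w^jy')=\psi(P_c(j))-\psi(Q_c(j))$ satisfy
\[
f_1=\delta,\qquad f_2=\delta-1,\qquad f_3\le-1,\qquad f_{j+3}=f_j-1 .
\]
In particular $f_j<0$ for $j\geq2$. Hence
\[
\sum_{j\geq1}p^{-j}f_j<\frac\delta p+\frac{\delta-1}{p^2}-\frac1{p^3}=\frac{(p+1)(p\delta-1)}{p^3}\le0 .
\]
By Th.~\ref{th-criterion}, there is no Hasse invariant for $(\omega_\Lambda,Y_w)$.
\end{proof}

\section{Applications and an open problem}\label{sec-applications}

\subsection{Integral models}\label{sec-models}
Keep the notation of Th.~\ref{th-shimura}. By an \emph{integral embedding} we mean a symplectic embedding $\GG\to GSp(V)$ of Shimura data together with a self-dual $K$-stable lattice $\Lambda\subset V_{\QQ_p}$. We use the following results.

\begin{enumerate}[label=(S\arabic*)]
\item The perfection of $S$ carries a $\Gc$-shtuka which is equivariant for the prime-to-$p$ Hecke action \cite[Th.~4.5.2]{PR}, \cite[Th.~I]{DHKZ}. Its strata are the $S_w$, with $w\in\KAdm(\mu)$. (Depending on conventions, $\mu$ is replaced by $\mu^{-1}$, which has the same width.)

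\item By functoriality of canonical models \cite[\S4]{PR}, \cite[\S4]{DHKZ}, every integral embedding induces a morphism from $S$ to a Siegel variety of hyperspecial level, compatibly with shtukas. The model is constructed by normalization from one integral embedding $(V_0,\Lambda_0)$. The lattice $\Lambda_0$ is ample and the corresponding morphism is finite.

\item There is a proper surjection $\rho:S^{\tor}\to S^{\min}$ from a toroidal compactification. It is an isomorphism over $S$, and $S$ is dense in both compactifications. The morphisms of (S2) extend to minimal compactifications, and the Hodge line bundle of $(V_0,\Lambda_0)$ is ample on $S^{\min}$. The integral minimal compactification and its boundary strata are flat. See \cite{MP} and \cite[Th.~D]{MW}.

\item The shtuka of (S1) extends to the perfection of $S^{\tor}$, with the same bound $\mu$ \cite[Cor.~A]{MW}. The $S_w$ are well positioned, and the strata of the extended shtuka are their partial toroidal compactifications \cite[Prop.~7.26]{MW}. These are the sets $\rho^{-1}(S_w^{\min})$ \cite[\S2.3]{LS}.
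\end{enumerate}

Let $A$ be the abelian scheme on $S$ attached to an integral embedding $(V,\Lambda)$, and let $\omega$ be its Hodge line bundle. Over the perfection of $S$, let $M$ be the contravariant Dieudonn\'e module of $A$. The cokernel of $F:\sigma^*M\to M$ is the Frobenius pullback of the Hodge filtration. Hence $\det(M:F\sigma^*M)\cong\omega^p$. Passing to dual lattices does not change a relative determinant, and a Frobenius twist raises it to the $p$th power. So, whichever normalization of the shtuka of $A$ is used, (S2) gives a Hecke-equivariant isomorphism
\begin{equation}\label{eq-hodge}
\omega_\Lambda\cong\omega^{p^e}
\end{equation}
on the perfection of $S$, for some $e\in\ZZ$.

\subsection{Affineness in Shimura varieties}

\begin{proof}[Proof of Th.~\ref{th-shimura}\textnormal{(a), (b)}]
For each group $K^{(i)}$ of Lemma~\ref{lem-balanced}, choose a stable lattice $\Lambda_i'$ in $V_{0,\QQ_p}$ which is contained in its dual. By Zarhin's trick, $\Lambda_i=(\Lambda_i')^4\oplus(\Lambda_i'^{\vee})^4$ is self-dual for a suitable polarization of $V_0^8$. It is again $K^{(i)}$-stable, and it defines an integral embedding.

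By Lemma~\ref{lem-balanced}, some orthogonal sum $\Lambda=\bigoplus_{i\geq0}\Lambda_i^{n_i}$ with $n_0\geq1$ is balanced. The Hodge line bundle of this embedding is $\omega=\bigotimes\omega_i^{n_i}$, where $\omega_i$ is that of $\Lambda_i$. By (S2), $\omega_0$ is ample and the other $\omega_i$ are pullbacks of ample bundles. So $\omega$ is ample on $S$. By (S3), it is ample on $S^{\min}$ for the same reason.

Pull back the Hasse invariants of Th.~\ref{th-uniform} by means of (S1) and \eqref{eq-hodge}. We obtain Hecke-equivariant sections on the perfections of the $\overline S_w$, with non-vanishing loci $S_w$. A suitable $p$-power of each is defined on $\overline S_w$ itself. This proves (a).

Part (b) follows. Indeed, the inclusion of the non-vanishing locus of a section is an affine morphism, and on a proper scheme the non-vanishing locus of a section of an ample bundle is affine.
\end{proof}

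\begin{proof}[Proof of Th.~\ref{th-shimura}\textnormal{(c)}]
The hypothesis on $\GG$ implies that the boundary of the complex minimal compactification has codimension at least two. By flatness, the same holds for $S^{\min}$.

Let $\tilde\rho:\tilde S^{\tor}\to\tilde S^{\min}$ be the map induced by $\rho$ on the normalizations of the reduced schemes. On each component, it is a proper birational morphism of normal varieties. So its fibers are connected. Every divisor in the boundary of $\tilde S^{\tor}$ is exceptional for $\tilde\rho$.

By (S4), the bundle $\omega_\Lambda$ extends to the perfection of $\tilde S^{\tor}$. We claim that \eqref{eq-hodge} extends to an isomorphism $\omega_\Lambda\cong\tilde\rho^*\omega^{p^e}$. After raising to a $p$-power, both bundles and the isomorphism on the interior are defined before perfection. The bundles then differ by a Cartier divisor $H$ supported on the boundary.

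Let $C$ be a curve contracted by $\tilde\rho$. By (S4), it lies in a single stratum of the extended shtuka. By Th.~\ref{th-criterion}(a), $\omega_\Lambda$ has degree zero on $C$. So does $\tilde\rho^*\omega$, and hence $H\cdot C=0$. The negativity lemma, which holds in every characteristic \cite[\S2.3]{Bi}, implies that an exceptional Cartier divisor of degree zero on all contracted curves is zero. This proves the claim.

The locus in $\tilde S^{\tor}$ where the shtuka lies in $\overline Y_w$ is closed, and by (S4) it is a union of fibers of $\tilde\rho$. It is thus $\tilde\rho^{-1}(Z)$ for a closed subset $Z\subset\tilde S^{\min}$. By the claim, the Hasse invariant gives a section of a positive power of $\tilde\rho^*\omega$ on the perfection of $\tilde\rho^{-1}(Z)$. The fibers of $\tilde\rho$ are proper and connected, so the section descends to the perfection of $Z$ by Lemma~\ref{lem-descent}.

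Its non-vanishing locus is affine because $\omega$ is ample. By (S4), this locus is the preimage of $S_w^{\min}$ in $\tilde S^{\min}$. Affineness is insensitive to perfection, so $S_w^{\min}$ is the image of an affine scheme under a finite surjection. It is affine by Chevalley's theorem.
\end{proof}

\subsection{Affineness in the affine flag variety}

\begin{proof}[Proof of Th.~\ref{th-adlv}]
Let $\Lambda$ be balanced, and write $\Lc$ for the line bundle $gK\mapsto\det(\Lambda:g\Lambda)$ on $LG/K$. The rule $gK\mapsto g^{-1}b\sigma(g)$ defines a morphism $LG/K\to[K\backslash Y]$. The pullback of $\omega_\Lambda$ along it has fiber
\[
\det(g\Lambda:b\sigma(g)\Lambda)\cong\det(\Lambda:g\Lambda)^{-1}\otimes\det(\Lambda:b\Lambda)\otimes\det(\Lambda:\sigma(g)\Lambda).
\]
The middle factor is constant. The last is $\sigma^*\Lc\cong\Lc^p$, because $\Lc$ is defined over $\mathbf F_p$. So the pullback is $\Lc^{p-1}$, which is ample on every Schubert variety $Z$ by \S\ref{sec-det}.

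By Lemma~\ref{lem-positive} and Th.~\ref{th-criterion}, there is a Hasse invariant for $(\omega_\Lambda,Y_w)$. Hence $X_w(b)\cap Z$ is the non-vanishing locus of a section of an ample bundle on a closed subscheme of $Z$. It is therefore affine.
\end{proof}

\subsection{Small primes}
Th.~\ref{th-criterion} decides the existence of Hasse invariants for every $p$, and \eqref{eq-criterion} may well hold for a given stratum below the uniform bound. When it fails, our argument says nothing about affineness. In particular, Th.~\ref{th-optimal} shows that the bound is optimal for Hasse generators, but not that it is optimal for affineness.

\begin{question}
For $p\le N(K)\,d(\mu)$, which of the strata $S_w^{\min}$ are affine?
\end{question}

\appendix
\section{Values of the bound}\label{app}
Suppose that $G$ is split with simple adjoint group. The table lists the largest value of $N(K)$ over the maximal parahoric subgroups, which is the largest mark, and its value for the Iwahori subgroup, which is the Coxeter number.

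\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|c|c|c|c|}
\hline
Type & $A_n$ & $B_n$, $C_n$ & $D_n$ & $E_6$ & $E_7$ & $E_8$ & $F_4$ & $G_2$\\ \hline
$K$ maximal & $1$ & $2$ & $2$ & $3$ & $4$ & $6$ & $4$ & $3$\\ \hline
$K$ Iwahori & $n+1$ & $2n$ & $2n-2$ & $12$ & $18$ & $30$ & $12$ & $6$\\ \hline
\end{tabular}
\end{center}

\medskip
In particular, if $G$ is classical, $K$ is maximal and $\mu$ is minuscule, then a Hasse generator exists for every odd $p$. The case $r=2$ of the proof of Th.~\ref{th-optimal}, where $\ff$ is a vertex, shows that $p=2$ must be excluded.

\end{document}
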